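# Scaling limits of random walk on critical long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join $x,y\in\mathbb Z^d$ independently with probability asymptotic to $\beta|x-y|^{-2d}$, and join all nearest neighbours. We determine the scaling limit of simple random walk on this graph for $d=1$ and $d=2$, the two dimensions in which it was unknown. For $d=1$, the effective resistance and the walk converge, without passing to subsequences, to a universal random resistance space and its diffusion. For $d=2$, the walk converges to Brownian motion, but in time $t$ it travels a distance $\sqrt t\,(\log t)^{\gamma/2+o(1)}$, where $\gamma=\pi^2\beta/(\pi^2\beta+2)$.

## 1. Introduction

Let $G$ be the graph on $\mathbb Z^d$ in which each pair $\{x,y\}$ is an edge independently with probability $p_{x-y}$, where
$$p_z=p_{-z},\qquad p_z=1\ \text{ if }|z|=1,\qquad |z|^{2d}p_z\to\beta\in(0,\infty).\tag{1.1}$$
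Let $X$ be simple random walk on $G$ started at $0$, and let $R_G$ be the effective resistance. Write $\mathfrak m=\sum_zp_z$ for the mean degree and $\rho_n=\mathbb E R_G(0,ne_1)$.

### Previous results

The graph distance in $G$ is well understood. It grows like $|x|^\theta$ with $\theta\in(0,1)$ (Ding and Sly [14], Bäumler [1]), balls have volume exponent $d/\theta$ (Bäumler [2]), and for a self-similar kernel the metric has a scaling limit (Ding, Fan and Huang [11]).

For kernels decaying like $|z|^{-s}$, the walk has a stable limit when $d<s<\min(2d,d+2)$ [7, 4]. It has a Brownian limit when $\sum|z|^2p_z<\infty$ [10], which covers (1.1) for $d\ge3$. For $d=1,2$ the walk is recurrent [3], and the best results were the following.

* For $d=1$ and the self-similar kernel, resistances grow like $n^{\delta(\beta)}$ up to constants (Ding, Fan and Huang [12, 13]), and the spectral dimension is $2/(1+\delta)$ (Fan and Huang [16]). Fan, Huang and Kumagai [17] showed that there is no scaling limit in a single fixed realization of $G$. They describe the scaling limit of the walk in the critical model as a challenging open problem.
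* For $d=2$, the on-diagonal heat kernel was known up to logarithmic factors (Can, Croydon and Kumagai [6]). If the random edges are replaced by conductances comparable to $|z|^{-4}$, the correct scaling is $\sqrt{t\log t}$ (Bou-Rabee and Dario [5]).

### New results

For $d=1$, let $\omega$ be a Poisson process of edges $\{x,y\}\subset\mathbb R$ with intensity $\beta|x-y|^{-2}dx\,dy$ on $\{x<y\}$. Let $\omega_n$ be the edge set of $G$ scaled by $1/n$. Then $\omega_n\to\omega$ in law. Here convergence is tested against bounded continuous functions supported, for some $\varepsilon>0$, on pairs of length at least $\varepsilon$ with an endpoint in $[-1/\varepsilon,1/\varepsilon]$.

**Theorem A.** *Let $d=1$. For each $\beta>0$ there are $\delta\in(0,1)$ and a continuous pseudometric $R$ on $\mathbb R$, which is a measurable function of $\omega$, such that the following hold for every kernel satisfying (1.1).*

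1. *The sequence $\rho_n$ is regularly varying with index $\delta$, and $(\omega_n,\rho_n^{-1}R_G(\lfloor n\cdot\rfloor,\lfloor n\cdot\rfloor))\to(\omega,R)$ in law, locally uniformly in the second coordinate. For $\lambda>0$ and $z\in\mathbb R$, $R(\lambda\cdot+z,\lambda\cdot+z)$ has the law of $\lambda^\delta R$.*
2. *Almost surely, $R(x,y)=0$ exactly when $x=y$ or $\{x,y\}\in\omega$. Let $\Pi:\mathbb R\to F$ be the quotient map. Then $(F,R)$ is a resistance metric space, and it carries a diffusion $\mathcal X$ with speed measure $\Pi_*\mathrm{Leb}$, started at $\Pi(0)$.*
3. *One can couple copies $G_n$ of $G$ with $\omega$ so that, almost surely, the convergence in part 1 holds and the quenched law of $\Pi(n^{-1}X_{\lfloor\mathfrak m n\rho_nt\rfloor})$ converges to that of $\mathcal X_t$, locally uniformly in $t$. The finite-dimensional distributions of $n^{-1}X_{\lfloor\mathfrak m n\rho_nt\rfloor}$ converge to those of $\Pi^{-1}(\mathcal X_t)$.*

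**Theorem B.** *Let $d=2$, assume (1.1), and put*
$$\gamma=\frac{\pi^2\beta}{\pi^2\beta+2},\qquad \sigma_n=\Big(\frac{\pi\beta}2+\frac1\pi\Big)\frac{\log n}{\rho_n}.$$

1. *We have $\rho_n=(\log n)^{1-\gamma+o(1)}$ and $\sigma_n=(\log n)^{\gamma+o(1)}$. Moreover $R_G(0,z)/\rho_{\lfloor|z|\rfloor}\to1$ in $L^2$ as $|z|\to\infty$.*
2. *If $|z|^4p_z=\beta+O((\log|z|)^{-\varepsilon})$ for some $\varepsilon>0$, then $\sigma_n/(\log n)^\gamma$ has a limit in $(0,\infty)$.*
3. *The quenched law of $(n^{-1}X_{\lfloor\mathfrak m n^2t/\sigma_n\rfloor})_{t\ge0}$ converges in probability to the law of $\sqrt2$ times standard planar Brownian motion, in the locally uniform topology.*

We do not compute $\delta(\beta)$, and we use throughout that nearest-neighbour edges are open.

### Methods

For Theorem A we show that any two subsequential limits are comparable, and then that the optimal comparison constants coincide. This outline is due to Gwynne and Miller [19] and was used for the graph distance in [11]; see also [9] for planar percolation. Resistances have no geodesics, so we carry out both steps differently. The first uses extremal length [15], averaged over scales. The second inserts a single edge to force current through a place where the two limits differ.

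For Theorem B, let $\sigma(k)$ be the conductivity and $T(k)$ the two-point resistance at scale $e^k$. An edge of length $e^k$ acts as a conductance $1/T(k)$, because current must first reach its endpoints. This suggests
$$T'=\frac1{\pi\sigma},\qquad\sigma'=\frac{\pi\beta}{2T},$$
whence $\sigma\approx k^\gamma$. Such effective-medium approximations are classical in physics [21], and were applied non-rigorously to power-law networks in [22]. We prove that here the approximation is asymptotically exact.

We will use Finner's inequality [18]: if $F_i\ge0$ are functions of independent variables, each variable entering at most two of the $F_i$, then $\mathbb E\prod F_i\le\prod\|F_i\|_2$. Constants $c,C$ may depend on the kernel and on parameters already fixed. Sections 2–6 treat $d=1$. Sections 7–9 treat $d=2$ and can be read independently.

## 2. A priori estimates in dimension one

For the self-similar kernel, estimates of this type appear in [12, 13]. We need them for all kernels and prove them directly.

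In this section intervals consist of integers. Let $\mathcal E_I(f)$ be the sum of $(f(x)-f(y))^2$ over edges inside $I$, let $\mathcal E=\mathcal E_{\mathbb Z}$, and let $R_I$ be the resistance of the subgraph induced on $I$. Put
$$D(I)=1+\max R_I,\qquad A(n)=\max_{m\le n}\mathbb ED([0,m)),\qquad A_k=A(2^k).$$
Since $D$ is subadditive on adjacent intervals, $A(2n)\le2A(n)$.

The *ports* $\partial S$ of an interval $S$ are its vertices with a neighbour outside $S$. A function on $S$ that vanishes on $\partial S$ extends by zero at no cost in energy. Define
$$K_\eta(S)=\min\{\mathcal E_S(g):\ g=0\text{ on }\partial S,\ \ g=1\text{ at distance}\ge\eta|S|\text{ from }\partial S\}.$$

**Proposition 2.1.** *There is $\alpha\in(0,1)$ such that:*

*(a) $A(m)\le C(m/n)^\alpha A(n)$ for $m\le n$;*

*(b) $\big\|\max_{J\subset[0,n)}(n/|J|)^{\alpha/2}D(J)\big\|_q\le C_qA(n)$ for all $q<\infty$;*

*(c) for each $\eta>0$, the variables $A(n)K_\eta([0,n))$ are tight.*

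**Lemma 2.2.** *Let $s>0$. If $A_j\le C_02^{-s(k-j)}A_k$ for all $j\le k$, then*
$$\Big\|\max_{J\subset[0,2^k)}(2^k/|J|)^{s/2}D(J)\Big\|_q\le C(q,s,C_0)A_k.$$

*Proof.* We may take $q>2/s$. Let $M_j=\max_{m\le2^j}\|D([0,m))\|_q$. Subadditivity and Rosenthal's inequality give $M_{j+l}\le C_q(2^lA_j+2^{l/q}M_j)$. Fix $l$ with $C_q2^{l/q}\le2^{sl}/2$. Since $M_j\le2^j$ and $A_0=1$, induction gives $M_j\le C2^{-s(k-j)}A_k$ for $j\le k$. Every $J$ is a union of dyadic intervals, at most two of each length. So the norm is at most $2\sum_{j\le k}2^{(k-j)(s/2+1/q)}M_j\le CA_k$. ∎

Fix $\Lambda\ge2$ and $p_*>0$. A *$\kappa$-ring* around $z$ at scale $m$ is a function $h:\mathbb Z\to[0,1]$ with $\mathcal E(h)\le\kappa$ that equals $1$ on $[z-m,z+m]$ and $0$ outside $(z-\Lambda m,z+\Lambda m)$. We also require that no edge joins these two sets. A power of two $m$ is *$\kappa$-good* if such a ring exists with probability at least $p_*$.

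**Lemma 2.3.** *Let $|S|=n$ and $\vartheta<1/2$. If there are $L$ $\kappa$-good scales in $[\vartheta n,\eta n/\Lambda]$ and $L'$ in $[1,\eta n/\Lambda]$, then*
$$\mathbb P(K_\eta(S)>\kappa/2)\le C(\Lambda,p_*)\Big(\frac1L+\frac{\log(1/\vartheta)}{L'}\Big).$$

*Proof.* Fix $z$ and $L$ good scales. Let $m'\ge2\Lambda m$. A pair is relevant to the ring events at both scales $m$ and $m'$ only if it joins $(z-\Lambda m,z+\Lambda m)$ to the complement of $[z-m',z+m']$. Some such pair is open with probability at most $Cm/m'$, so the two events have covariance at most $Cm/m'$.

By Chebyshev's inequality, at least $p_*L/2$ of the rings exist with probability at least $1-C/L$. An edge on which a ring varies has an endpoint in that ring's annulus, so only boundedly many rings vary on any given edge. The average $h_z$ of the rings therefore has energy at most $C\kappa/L$.

Perform this construction in a copy of $G$ that agrees with $G$ inside $S$ and is resampled elsewhere. This copy is independent of $\partial S$. Use the first $L$ scales at the two ends of $S$, which covers all ports within $\vartheta n$ of an end. Use the $L'$ scales at each other port. The expected number of other ports is at most $C\log(1/\vartheta)$. If all the constructions succeed, $1-\max_zh_z$ is admissible for $K_\eta(S)$ and has energy at most $\sum_z\mathcal E_S(h_z)$. A union bound and Markov's inequality finish the proof. ∎

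*Proof of Proposition 2.1.* **Step 1: growth.** Choose $\Lambda_0$ so that, for every $m$, with probability at least $3/4$ no edge joins $[-2m,2m]$ to the complement of $S_m=(-\Lambda_0m,\Lambda_0m)$. Call $m$ *$\kappa$-standard* if $\mathbb P(K_{1/(2\Lambda_0)}(S_m)\le\kappa)\ge3/4$. Such an $m$ is $\kappa$-good for the parameters $(\Lambda_0,1/2)$, and satisfies $A(m)\ge c/\kappa$.

Apply Lemma 2.3, choosing $L$, then $\vartheta$, then $L'$. We obtain $\ell$ such that whenever $\ell$ consecutive powers of two are $\kappa$-standard, the next is $\kappa/2$-standard. Hence
$$2^k,\dots,2^{k+\ell-1}\ \ \kappa\text{-standard}\quad\Longrightarrow\quad A_{k+j}\ge c2^{j/\ell}/\kappa\ \text{ for all }j\ge0.\tag{2.1}$$
Put $\alpha=1/(2\ell)$. Call $k$ an *$s$-record* if $A_j\le2^{-s(k-j)}A_k$ for all $j\le k$. The first $\ell$ scales are $\kappa$-standard for some $\kappa$, so there are infinitely many $\alpha$-records.

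**Step 2: records produce rings.** Let $k$ be a large $\alpha/2$-record, and choose $m\le2^k$ with $\mathbb ED([0,m))=A_k$. Let $w=\vartheta_12^k$, where $\vartheta_1$ is a small fixed power of two. By Lemma 2.2 and the Paley–Zygmund inequality, with probability at least $c$ we have $D([0,m))\ge A_k/2$ while all subintervals of length at most $6w$ have $D\le A_k/300$.

On this event there are $x<y$ and $g$ with $g(x)=0$, $g(y)=1$ and $\mathcal E_{[0,m)}(g)\le3/A_k$. The function $g$ oscillates by at most $1/10$ on intervals of length at most $6w$. Let $I$ be the union of the blocks $[iw,(i+1)w)$ contained in $[x,y]$; there are at least five. Truncating and rescaling $g$ gives a function on $I$, of energy at most $5/A_k$, that is $0$ on one end block and $1$ on the other. There are at most $\vartheta_1^{-2}$ possible $I$. So some deterministic $I$, of length $N\le2^k$, carries such a function with probability at least $c$.

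Require such functions on $[1,N]$ and on $[-N,-1]$, equal to $1$ on the blocks next to $0$. Require also that every edge of length at least $w$ with an endpoint in $[-N,N]$ lies inside one of these two intervals. These three events are independent and have probability at least $c$. Extending by $1$ at $0$ and by $0$ outside $[-N,N]$ gives a ring. Thus $\vartheta_12^k$ is $(10/A_k)$-good, with parameters independent of $k$.

**Step 3: records have bounded gaps.** Let $k$ be a large $\alpha$-record, and put $W_j=\max_{i\le j}2^{-\alpha i/2}A_i$. Then $W_k\ge2^{\alpha l/2}W_{k-l}$. The sequence $W$ increases only at $\alpha/2$-records, each time by a factor at most $2$. So $(k-l,k]$ contains at least $\alpha l/2$ such records $j$, and each has $A_j\ge2^{-l}A_k$. By Step 2 and Lemma 2.3, for any $\eta,\varepsilon,b$ there is $C$ such that, for all large $\alpha$-records $k$,
$$\mathbb P\big(K_\eta([0,n))>C/A_k\big)\le\varepsilon\qquad(2^k\le n\le b2^k).\tag{2.2}$$
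Now (2.1) gives $A_{k+j}\ge c2^{2\alpha j}A_k$, so another $\alpha$-record occurs within bounded distance of $k$. This proves (a). Lemma 2.2 gives (b), and (2.2) gives (c). ∎

## 3. Subsequential limits

We consider sequences $n\to\infty$ in which every power of two eventually divides $n$. Any sequence can be rounded to such a sequence $n'$ with $n'/n\to1$. By Proposition 2.1, this does not affect the limit in Theorem A(1).

Let $\mathcal I$ be the family of half-open real intervals with dyadic rational ends. For $I\in\mathcal I$, consider the rescaled resistance $R^n_I=R_{nI}(n\cdot,n\cdot)/A(n)$ and the corresponding energy $E_I^n=A(n)\mathcal E_{nI}$. Functions on $I\cap n^{-1}\mathbb Z$ are regarded as step functions on $\bar I$.

By Proposition 2.1(b), along a subsequence $(\omega_n,(R_I^n))$ converges in law to some $(\omega,(R_I))$, uniformly for each $I$, where the $R_I$ are continuous pseudometrics. We may also assume that $A(rn)/A(n)\to a(r)$ for dyadic rational $r>0$. We call $(\omega,(R_I))$ a *limit*. When working with a single limit, we take the convergence to be almost sure.

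From now on $D(I)=\max R_I$. The ports $\partial I$ are the two ends of $I$ and the endpoints in $I$ of edges of $\omega$ leaving $I$. They form a countable compact set that accumulates only at the ends, and the discrete ports converge to it. Almost surely, the endpoints of edges of $\omega$ are distinct and are not dyadic rationals.

### Energy forms

A *charge* is a finitely supported signed measure $\mu$ of total mass zero. For charges and continuous functions on $\bar I$, put
$$u_\mu=-\tfrac12\sum_y\mu(y)R_I(\cdot,y),\qquad Q_I(\mu)=\langle\mu,u_\mu\rangle,\qquad E_I(f)=\sup_\mu\{2\langle\mu,f\rangle-Q_I(\mu)\}.$$
The discrete energies satisfy the same formula. In particular $Q_I\ge0$, and duality gives the first of the following properties.

**(F1)** Modulo constants, $\{E_I<\infty\}$ is a Hilbert space in which the *potentials* $u_\mu$ are dense, and $E_I(u_\mu,f)=\langle\mu,f\rangle$. Also $|f(x)-f(y)|^2\le R_I(x,y)E_I(f)$, and $Q_I(\mu)=\max_f\{2\langle\mu,f\rangle-E_I(f)\}$.

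**(F2)** If $f_n\to f$ uniformly, then $E_I(f)\le\liminf E^n_I(f_n)$. If $E_I(f)<\infty$, some such sequence has $E_I^n(f_n)\to E_I(f)$. Consequently $E_I(\chi\circ f)\le E_I(f)$ for $1$-Lipschitz $\chi$.

The first assertion follows from the supremum formula. The second holds for potentials, using the discrete potentials, and extends by density.

**(F3)** Let $I$ be partitioned into $I_1,\dots,I_N\in\mathcal I$. If $f$ *respects* the edges between different parts, meaning that it agrees at the two endpoints of each, then $E_I(f)=\sum E_{I_i}(f)$. Otherwise $E_I(f)=\infty$.

*Proof.* The last assertion holds because a discrete edge has rescaled resistance at most $1/A(n)\to0$. The inequality $\ge$ follows from (F2).

For $\le$, the set $K=f(\bigcup\partial I_i)$ is countable and compact. Hence $\chi_\varepsilon(t)=\int_0^t\mathbf 1\{\operatorname{dist}(s,K)>\varepsilon\}ds$ tends uniformly to $t$ as $\varepsilon\to0$. Let $f_n$ be given on each $I_i$ by (F2). For large $n$, the two values of $f_n$ on any discrete edge between different parts are within $\varepsilon$ of a single point of $K$. So $\chi_\varepsilon\circ f_n$ is constant on these edges, and $E_I(\chi_\varepsilon\circ f)\le\sum E_{I_i}(f)$. Let $\varepsilon\to0$ and use lower semicontinuity. ∎

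### Probabilistic properties

The *data* of $I$ are the edges inside $I$ together with $(R_J)_{J\subset I}$.

**(L1)** The law is invariant under dyadic translations. The data of disjoint intervals are independent of each other and of all remaining edges.

**(L2)** The function $a$ is nondecreasing, and $cr/s\le a(r)/a(s)\le C(r/s)^\alpha$ for $r\le s$. The variable $H(I)=\sup_{J\subset I}(|I|/|J|)^{\alpha/2}D(J)$ satisfies $\|H(I)\|_q\le C_qa(|I|)$. In particular, functions of finite energy are $\alpha/4$-Hölder.

**(L3)** Given $\eta,\varepsilon>0$, there is $b$ such that each $I$ carries, with probability at least $1-\varepsilon$, a *cutoff*: a function that is $0$ on $\partial I$, is $1$ at distance more than $\eta|I|$ from $\partial I$, and has energy at most $b/a(|I|)$.

These follow from the discrete model and Proposition 2.1. For (L3) use Fatou's lemma, the Arzelà–Ascoli theorem and (F2).

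**(L4)** There is $\theta'<1$ with $a(r)\le CN^{\theta'}a(r/N)$ for all powers of two $N$.

To see this, split an interval $I$ of length $r$ into $N$ equal parts $J$ and contract each part. The resulting graph is self-similar long-range percolation. Its diameter $\Delta$ satisfies $\mathbb E\Delta\le CN^\theta$ with $\theta<1$ [14, 1]. Summing along a shortest path gives $D(I)^2\le(\Delta+1)\sum_JD(J)^2$. Since $\mathbb ED(I)\ge ca(r)$ by (L3), we may take $\theta'=(1+\theta)/2$.

## 4. Any two limits are comparable

Let $M$ be a large power of two and put $\nu=\alpha/128$. A *cell of level $k$* is an interval $[iM^{-k},(i+1)M^{-k})\subset[0,1)$. Write $a_k=a(M^{-k})$, and $3B$ for the concentric triple of a cell $B$. A family of cells is *$(m,u)$-dense* if every level-$m$ cell is contained in members of the family at no fewer than $um$ of the levels $1,\dots,m$.

**Lemma 4.1.** *For each large $M$ there is $C_*$ such that the following holds almost surely. Let $I$ be a cell, and let $f$ be an $\alpha/4$-Hölder function on $\bar I$ that respects all edges in $I$. Let $\mathcal B_m$ be $(m,\frac12-\nu)$-dense along some sequence $m\to\infty$. Then, along this sequence,*
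$$E_I(f)\le C_*\liminf_m\frac1m\sum_{k\le m}\frac1{a_k}\sum_{\substack{B\in\mathcal B_m,\ B\subset I\\ \text{of level }k}}(\operatorname{osc}_Bf)^2.$$

*Proof.* We work in the discrete graph, with $n$ large depending on $m$. For a level-$m$ cell with ancestors $I_0\supset\dots\supset I_m$, put $T_k=3I_k$. Let $N_k$ be the number of edges from $T_k$ to $T_{k-1}^c$.

**Step 1: few annuli are jumped twice.** An edge counted in exactly $j$ of $N_1,\dots,N_m$ joins $T_{i+j}$ to $T_i^c$ for some $i<m$. For given $i$ and $j$, the expected number of such edges is at most $CM^{-j}$, with $C$ independent of $M$. So for large $M$,
$$\mathbb E M^{(1-8\nu)\sum N_k}\le\exp\Big(Cm\sum_{j\ge1}M^{-8\nu j}\Big)\le2^m.$$
Call the cell *exceptional* if $\sum N_k\ge(1-8\nu)m$. The expected number of exceptional cells is at most $2^mM^{16\nu m}$. With probability at least $1-2^{-m}$, there are therefore at most $4^mM^{\alpha m/8}$ of them. Their images under $f$ then have total length $O((4M^{-\alpha/8})^m)=o(1)$. Every other cell has $N_k\ge2$ at fewer than $(\frac12-4\nu)m$ levels.

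**Step 2: most annuli have small capacity.** The annulus $T_{k-1}\setminus T_k$ is determined by $B=I_k$. Call $B$ *shielded* if there is a function $\varphi_B$ on this annulus such that

* $\varphi_B=1$ at vertices with a neighbour in $T_k$;
* $\varphi_B=0$ at vertices with a neighbour outside $T_{k-1}$;
* its rescaled energy inside the annulus is at most $b/a_k$.

In the Poisson limit, the first set of vertices and $\partial T_{k-1}$ are disjoint compact sets. Up to scaling and translation, their joint law is one of $M$ possibilities. So Proposition 2.1(c), applied to $T_{k-1}$, shows that $B$ is unshielded with probability at most any prescribed $\varepsilon_1$, once $b$ is large.

This event depends only on edges with an endpoint in the annulus, and the annuli of $I_1,\dots,I_m$ are disjoint. By Finner's inequality, some level-$m$ cell has $\nu m$ or more unshielded ancestors with probability at most $M^m2^m\varepsilon_1^{\nu m/2}$. We choose $\varepsilon_1$ to make this at most $2^{-m}$.

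By Fatou's lemma and Borel–Cantelli, almost surely, for every large $m$ the conclusions of both steps hold for infinitely many $n$. The rest of the argument is deterministic and uses those $n$.

**Step 3: extremal length.** Give each discrete edge $e$ in $I$ the length
$$W(e)=\frac1{\nu m}\sum_B(\operatorname{osc}_Bf)\,|\nabla_e\varphi_B|.$$
The sum is over shielded $B\in\mathcal B_m$ of level at most $m$, contained in $I$, whose annulus contains $e$. An edge lies in at most $3M$ annuli of each level. By Cauchy–Schwarz, $A(n)\sum_eW(e)^2\le C_*\Sigma_m$, where $\Sigma_m$ is the expression under the $\liminf$.

Fix a charge $\mu$ supported on a finite set $V$ of dyadic points of $I$, and fix $\varepsilon>0$. We claim that, for large $m$ and then large $n$, every self-avoiding path in $I$ between points $z,z'\in V$ has length at least $|f(z)-f(z')|-\varepsilon$.

Since $f$ is continuous and respects $\omega$, its increments on discrete edges tend to zero uniformly as $n\to\infty$. Hence the images of the closed level-$m$ cells visited by the path cover the interval between $f(z)$ and $f(z')$, up to a set whose measure tends to zero. Discard the exceptional cells, and the cells within $2M^{-k_0}$ of $z$ or $z'$. If $k_0$ is a large constant exceeding the level of $I$, the total measure lost is at most $\varepsilon$.

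Each remaining cell has at least $2\nu m-k_0\ge\nu m$ ancestors $B=I_k\in\mathcal B_m$ with $k>k_0$ that are shielded and have $N_k\le1$. The path visits $T_k$, and starts and ends outside $T_{k-1}$. It thus crosses the annulus twice along edge-disjoint subpaths. At most one crossing is a single edge, so $\varphi_B$ varies by at least $1$ along the path. Each remaining value of $f$ therefore lies in $f(\bar B)$ for at least $\nu m$ cells $B$ with this property. Integrating over these values proves the claim.

Put $g_n(y)=\min_{z\in V}(f(z)+\operatorname{dist}_W(z,y))$. Then $|g_n-f|\le\varepsilon$ on $V$ and $|\nabla_eg_n|\le W(e)$, so $E_I^n(g_n)\le C_*\Sigma_m$. Letting $n\to\infty$ gives
$$2\langle\mu,f\rangle-2\varepsilon\|\mu\|_1-Q_I(\mu)\le C_*\Sigma_m.$$
Let $m\to\infty$ and $\varepsilon\to0$, and take the supremum over $\mu$. ∎

Call a level-$k$ cell $B$ *tame* if $H(B)\le b_1a_k$.

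**Lemma 4.2.** *If $b_1$ is large, then almost surely the tame cells are $(m,1-\nu/2)$-dense for all large $m$.*

*Proof.* Fix a chain $I_0\supset\dots\supset I_m$. For $j<m$, let $a_j\xi_j$ be the sum of $H$ over the children of $I_j$ other than $I_{j+1}$. Let $a_m\xi_m=H(I_m)$. The $\xi_j$ are independent, with uniformly bounded moments of each order. Since $|I|^{-\alpha/2}H(I)$ is subadditive, (L2) gives
$$H(I_k)\le Ca_k\sum_{j\ge k}M^{-\alpha(j-k)/2}\xi_j.$$
So the number of $k\in[1,m]$ for which $I_k$ is not tame is at most $\sum_{j=1}^m w_j$, where
$$w_j=\#\{k\le j:\xi_j>cb_1M^{\alpha(j-k)/4}\}.$$
Let $\Theta^{\nu/2}=8M$. Using a high moment of $\xi_j$ and then taking $b_1$ large, we get $\mathbb E\Theta^{w_j}\le2$. Hence $\mathbb P(\sum w_j\ge\nu m/2)\le(4M)^{-m}$. Sum over the $M^m$ chains and apply Borel–Cantelli. ∎

Now take two limits with the same $\beta$, possibly from different kernels, and mark the second by primes. Couple them with the same $\omega$, conditionally independently given $\omega$. Given $\omega$, the data of disjoint intervals are independent, with laws depending only on the edges inside each interval. So (L1) holds for the pair. We use common values of $\alpha$, $M$ and $b_1$.

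**Proposition 4.3.** *There is a deterministic $C$ such that almost surely $C^{-1}E_I\le E_I'\le CE_I$ for all cells $I$.*

*Proof.* Let $t_m$ be a median of $(a_k/a'_k)_{1\le k\le m}$, and let $E_I(f)<\infty$. Apply Lemma 4.1 to $E'$, using the cells that are tame for the first limit and whose level satisfies $a_k/a_k'\le t_m$. For these cells $(\operatorname{osc}_Bf)^2\le b_1a_kE_B(f)$. By (F3),
$$E'_I(f)\le C(\liminf t_m)E_I(f).$$
Symmetrically, $E_I\le C(\liminf t_m^{-1})E_I'$. Neither lower limit is zero, because by (L3) both forms are finite on some nonconstant function. Hence both are finite. ∎

## 5. Uniqueness

**Theorem 5.1.** *For two limits coupled as above, there is a deterministic $c$ such that almost surely $E'_I=cE_I$ for all $I\in\mathcal I$.*

*Proof.* By (F3) and translation invariance it suffices to treat cells. Multiply $E'$ by a constant so that the optimal deterministic bounds, over all cells, read
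$$E'_I\le E_I\le\lambda E'_I.$$
Suppose that $\lambda>1$. For a cell $J$ write $x_-,x_+$ for its ends. Call a level *favourable* if its cells satisfy

**(T1)** $R_J'(x_-,x_+)\ge\sqrt\lambda\,R_J(x_-,x_+)$

with probability at least $1/2$. Exchanging the two limits and renormalizing reverses the inequality in (T1). So we may assume that, along a sequence $m\to\infty$, at least half of the levels $1,\dots,m$ are favourable. We will find $c_*>0$ such that $Q_I'\ge(1+c_*)Q_I$ for all cells. This gives $(1+c_*)E_I'\le E_I$, contradicting optimality.

Define the *gain* of $f$ in $J$ by
$$g_J(f)=E_J(f)-\inf\{E'_J(u):u=f\text{ on }\partial J\}\ge0.$$

**Step 1: test cells.** Let $J$ have level $l$. Let $Z_\pm$ be its two end subintervals of relative length $\varepsilon$, a small power of two. Call $J$ a *test cell* if it satisfies (T1) and the following conditions.

**(T2)** The sum of $D$ over the three parts of $3J$ of length $|J|$ is at most $ba_l$.

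**(T3)** Some $\varphi$ vanishing on $\partial(3J)$ has $\varphi(x_-)=1$, $\varphi(x_+)=0$ and $E_{3J}(\varphi)\le b/a_l$.

**(T4)** $D(Z_\pm)\le\varepsilon^{\alpha/2}a_l$.

**(T5)** Every edge leaving $J$ starts in $Z_-\cup Z_+$ and ends in $3J$.

Fix $b$ so that (T2)–(T4) hold with probability at least $3/4$ for all small $\varepsilon$. This is possible by (L2), and by (L3) applied to the interval of length $|J|$ centred at $x_-$. The probability of (T5) is positive and independent of $l$. Conditioning on (T5) amounts to deleting some edges leaving $J$. This does not affect (T1), (T2) or (T4), and by (F3) it preserves (T3). So a cell of favourable level is a test cell with probability at least some $p_*=p_*(\varepsilon)>0$.

We claim that if $\varepsilon$ is small and $J$ is a test cell, then, writing $\Delta f=f(x_+)-f(x_-)$,
$$E_J(f)\le32b^3(\Delta f)^2/a_l\quad\Longrightarrow\quad g_J(f)\ge c(\Delta f)^2/a_l.\tag{5.1}$$
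Moreover this remains true if a point of $Z_-\cup Z_+$ is added to $\partial J$.

To prove it, normalize $f(x_-)=0$ and $f(x_+)=1$. Let $h$ and $h'$ minimize $E_J$ and $E_J'$ with these two values. By (T1)–(T3),
$$\frac1{ba_l}\le E_J(h)\le\frac b{a_l},\qquad E_J'(h')\le\lambda^{-1/2}E_J(h).$$
By (T4), $h$ and $h'$ are within $\vartheta=(\lambda b\varepsilon^{\alpha/2})^{1/2}$ of $0$ on $Z_-$, and of $1$ on $Z_+$. Let $\tilde h$ be $(h-\vartheta)/(1-2\vartheta)$ truncated to $[0,1]$, and define $\tilde h'$ likewise. By orthogonality and (F2),
$$E_J(\tilde h-h)=E_J(\tilde h)-E_J(h)\le C\vartheta/a_l,$$
and similarly with primes.

The function $u=f-\tilde h+\tilde h'$ equals $f$ on $\bar Z_-\cup\bar Z_+$. It differs from $h'+(f-h)$ by a function of $E_J'$-energy at most $C\vartheta/a_l$. Since $f-h$ vanishes at $x_\pm$, orthogonality gives
$$E'_J(h'+f-h)\le\lambda^{-1/2}E_J(h)+E_J(f-h)=E_J(f)-(1-\lambda^{-1/2})E_J(h).$$
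Hence $a_lg_J(f)\ge(1-\lambda^{-1/2})/b-C\sqrt\vartheta$, which proves (5.1). Fix such an $\varepsilon$, with $\varepsilon^{\alpha/2}\le1/(6b)$.

**Step 2: test cells are abundant.** Let $s$ be a large integer and $N=\lfloor M^{s-1}/3\rfloor$. Call a level-$k$ cell *rich* if it contains at least $p_*N/2$ disjoint triples $3J$ of test cells of level $k+s$.

Given a chain $I_1\supset\dots\supset I_m$, choose for each $k$ a child of $I_k$ other than $I_{k+1}$, and pack $N$ triples into it. All these triples are disjoint, so each edge is relevant to at most two of their test events. If $\mathbf 1_J$ is the indicator of a test event at a favourable level, then $\|e^{-\mathbf 1_J/2}\|_2\le e^{-0.3p_*}$. By the Finner and Markov inequalities, $r$ specified cells $I_k$ with $k+s$ favourable all fail to be rich with probability at most $e^{-p_*Nr/20}$.

Take $s$ large. A union bound shows that almost surely, for all large $m$, no chain has more than $\nu m/4$ such failures. So along our sequence, the tame rich cells of level at least $\sqrt m$ are eventually $(m,\frac12-\nu)$-dense.

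Fix a cell $I$ and a charge $\mu$ supported on dyadic points of $I$. Let $f=u_\mu$ be its potential for $E_I$, and put $\varepsilon_0=1/(2C_*)$. Call a level-$k$ cell $B\subset I$ *active* if it is tame and rich and
$$(\operatorname{osc}_Bf)^2>\varepsilon_0a_kE_B(f).$$
Let $\Gamma_k$ be the sum of $(\operatorname{osc}_Bf)^2/a_k$ over active cells of level $k$. The tame rich cells that are not active contribute at most $\varepsilon_0E_I(f)$ per level in Lemma 4.1. Therefore
$$\liminf_m\frac1m\sum_{\sqrt m\le k\le m}\Gamma_k\ge\varepsilon_0E_I(f)=\varepsilon_0Q_I(\mu).\tag{5.2}$$

**Step 3: inserting one edge.** Let $l=k+s$. By (F3), the quantities $Q_I(\mu)$, $Q_I'(\mu)$ and $g_J=g_J(u_\mu)$ are functions of the data of the level-$l$ cells and of the remaining edges. A superscript $e$ denotes their values after an edge $e$ between two such cells is added.

We claim that $s$ can be fixed, independently of $I$, $\mu$ and $k$, so that the following holds. *Each active cell $B$ of level $k$ contains a test cell $J$ of level $l$ such that*
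$$g_J^e\ge c(\operatorname{osc}_Bf)^2/a_k\tag{5.3}$$
*for all $e$ in a set of pairs joining $J$ to $B\setminus3J$ that has Poisson intensity at least $c$.*

Write $O=\operatorname{osc}_Bf$. By richness and (L4), some test cell with $3J\subset B$ satisfies
$$E_{3J}(f)\le CM^{-s}O^2/a_k\le\eta_s\,O^2a_l/a_k^2,$$
where $\eta_s\to0$ as $s\to\infty$. By (T2), $\operatorname{osc}_{3J}f\le O/8$ for large $s$. Since $B$ is active, $f$ also oscillates by at most $O/8$ on subintervals of $B$ of a fixed small relative length. So for all $x$ in some such subinterval, $|f(x)-f(y)|\ge O/4$ for every $y\in3J$. In particular $x\notin3J$.

Add $e=\{x,y\}$ with $y\in J$. This restricts $E_I$ to functions that agree at $x$ and $y$. The new potential is the orthogonal projection
$$f^e=f-tv,\qquad v=\tfrac12\big(R_I(y,\cdot)-R_I(x,\cdot)\big),\qquad t=\frac{f(x)-f(y)}{R_I(x,y)}.$$
Tameness gives $|t|\ge O/(4b_1a_k)$, so $E_J(f)\le C\eta_st^2a_l$.

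We need two bounds on $v$. First, let $\tilde v$ be $v$ truncated to $[\min_{\bar J}v,\max_{\bar J}v]$. It is also the truncation of $\tilde v+r(v-\tilde v)$ for each $r>0$. By (F2), letting $r\to0$, we get $E_I(\tilde v,v-\tilde v)\ge0$. Thus
$$E_J(v)\le E_I(\tilde v)\le E_I(\tilde v,v)=\tilde v(x)-\tilde v(y)\le\sqrt{D(J)E_J(v)},$$
and so $E_J(v)\le ba_l$.

Second, (T3) gives $R_I(x_-,x_+)\ge a_l/b$. By (T4), the number $\frac12(R_I(y,x_+)-R_I(y,x_-))$ is at least $a_l/(3b)$ for $y\in Z_-$, and at most $-a_l/(3b)$ for $y\in Z_+$. The other term in $\Delta v$ does not depend on $y$. So for each $x$, we have $|\Delta v|\ge a_l/(3b)$ for all $y$ in one of the two intervals $Z_\pm$.

For these pairs and large $s$,
$$|\Delta f^e|\ge|t|a_l/(4b),\qquad E_J(f^e)\le2bt^2a_l.$$
Now (5.1) gives $g_J^e\ge ct^2a_l$. With $s$ fixed, $a_l\ge ca_k$, and (5.3) follows. The pairs used have Lebesgue measure at least $c|B|^2$, and hence intensity at least $c$.

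**Step 4: conclusion.** For large $k$, the charge $\mu$ is supported on ends of level-$l$ cells. Replace $f$ in each such cell by the minimizer in the definition of $g_J$. By (F1) and (F3),
$$Q_I'(\mu)-Q_I(\mu)\ge\sum_Jg_J.$$
Let $\Phi$ be the indicator of $\{Q'_I(\mu)<(1+c_*)Q_I(\mu)\}$, with $c_*$ to be chosen. Adding $e=\{x,y\}$ does not increase $Q_I'(\mu)$. It decreases $Q_I(\mu)$ by $(f(x)-f(y))^2/R_I(x,y)\le\|\mu\|_1^2R_I(x,y)$. So for $e$ inside a level-$k$ cell we have $\Phi^e\ge\Phi_k$, where $\Phi_k$ is the indicator of
$$Q'_I(\mu)<(1+c_*)\Big(Q_I(\mu)-\|\mu\|_1^2\max_{B\text{ of level }k}D(B)\Big).$$
By (L2), $\Phi_k\to\Phi$ almost surely.

Let $P_J$ be the set of pairs joining $J$ to $I\setminus3J$. The Mecke formula for the Poisson process gives
$$\mathbb E[\Phi g_J]\ge\mathbb E\big[\Phi g_J;\,|\omega\cap P_J|=1\big]=\int_{P_J}\mathbb E\big[\Phi^eg_J^e;\,\omega\cap P_J=\emptyset\big]\frac{\beta\,dx\,dy}{|x-y|^2}.$$
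Test cells have $\omega\cap P_J=\emptyset$ by (T5). Summing over $J$ and using Step 3,
$$\mathbb E\big[\Phi\,(Q_I'(\mu)-Q_I(\mu))\big]\ge c_1\mathbb E[\Phi_k\Gamma_k],$$
where $c_1>0$ does not depend on $I$, $\mu$, $k$ or $c_*$. Average over $k$ and apply Fatou's lemma and (5.2). The left side is then at least $c_1\varepsilon_0\mathbb E[\Phi Q_I(\mu)]$.

With $c_*=c_1\varepsilon_0$, this forces $\Phi=0$ almost surely. Using a countable dense set of charges, we obtain $Q_I'\ge(1+c_*)Q_I$, the desired contradiction. ∎

## 6. Proof of Theorem A

**Part 1.** Take a limit and put $S_L=[-L,L)$. Let $R$ be the decreasing limit of $R_{S_L}$ as $L\to\infty$. Fix $K$ and $\varepsilon$. By Proposition 2.1(a) and (c), for large $L$ and then large $n$, with probability at least $1-\varepsilon$ there is a discrete function $\varphi$ with values in $[0,1]$ and rescaled energy at most $\varepsilon$, equal to $1$ on $[-K,K]$ and to $0$ on the ports of $S_L$ and outside $S_L$.

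For $x,y\in[-K,K]$, let $r=R^n_{S_L}(x,y)$. Multiply $\varphi$ by the unit-current potential from $x$ to $y$ in $S_L$, normalized to take values in $[0,r]$. Using the product as a test function gives
$$\frac r{(1+\sqrt{\varepsilon r})^2}\le\frac{R_G(nx,ny)}{A(n)}\le r.$$
So the rescaled $R_G$ converges in law to $R$, jointly with $\omega_n$. By uniform integrability $\rho_n/A(n)\to\mathbb ER(0,1)$, which is positive by (L3).

Normalize so that $\mathbb ER(0,1)=1$. By Theorem 5.1, any two normalized limits that are conditionally independent given $\omega$ are equal. Hence $R$ is a function of $\omega$, and is the same for all subsequences and kernels. This proves convergence.

It follows that $\rho_{\lfloor\lambda n\rfloor}/\rho_n\to\mathbb ER(0,\lambda)$ for every $\lambda>0$. So $\rho_n$ is regularly varying, with an index $\delta$ that depends only on $\beta$, and the scaling relation follows. Since $\rho_n\asymp A(n)$, (L2) and (L4) give $\alpha\le\delta\le\theta'<1$.

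**Part 2.** The form dual to $R$ is $E=\sup_LE_{S_L}$. We know that $R$ vanishes on edges. Let $x\ne y$ with $\{x,y\}\notin\omega$. We construct a compactly supported function of finite energy that is $1$ at $x$ and $0$ at $y$.

If $x$ is not an endpoint of an edge, use a cutoff of a small interval around $x$. Suppose instead that $\{x,x'\}\in\omega$. Take a small interval $S$ around $x$. Then $x$ is isolated in $\partial S$, so there is a smaller interval $U$ around $x$ with $\bar U\cap\partial S=\{x\}$. For small $\eta$, a cutoff $\varphi$ of $S$ equals $1$ on the compact set $\partial U\setminus\{x\}$. Add $(1-\varphi)\mathbf 1_U$ to the analogous function at $x'$. The sum is continuous and respects all edges, so it has finite energy by (F3).

Thus $R$ is a metric on $F$. On each finite subset it is a nondegenerate limit of resistance metrics, so it is a resistance metric. By (L2) and (L3), almost surely there are cutoffs $\varphi_L$ of $S_L$, along a sequence $L\to\infty$, with $\varphi_L(0)=1$ and $E(\varphi_L)\to0$. Hence $R(0,y)\to\infty$ as $|y|\to\infty$. So $\Pi$ is proper and closed balls of $F$ are compact.

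Compactly supported functions of finite energy form an algebra that separates the points of $F$ and vanishes nowhere. By Stone–Weierstrass, the resistance form is regular. By [20, Chapters 9–10], it defines, together with $\Pi_*\mathrm{Leb}$, a Hunt process $\mathcal X$ that has a transition density. Continuity of $\mathcal X$ is shown below.

**Part 3.** We use Croydon's theorem [8, Theorems 1.2 and 7.1]. Suppose that rooted resistance spaces with compact closed balls, regular forms and locally finite measures of full support converge to such a space in the Gromov–Hausdorff-vague sense, together with continuous maps into a fixed Polish space. Suppose also that
$$\lim_{r\to\infty}\liminf_nR_n(o_n,B(o_n,r)^c)=\infty,\tag{6.1}$$
where $o_n$ is the root. Then the images of the associated processes converge in law in the Skorokhod topology.

Give $G_n$ the metric $R_n=R_{G_n}/\rho_n$, the measure $\deg(x)/(\mathfrak mn)$, and the map $x\mapsto\Pi(x/n)$. After scaling space by $1/n$, these measures converge to Lebesgue measure by the ergodic theorem. Choose a Skorokhod coupling in which this convergence and that of part 1 are almost sure.

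Approximate $\varphi_L$ by potentials, as in (F2). This gives functions on $G_n$ that converge locally uniformly to $\varphi_L$, with energies tending to $E(\varphi_L)$. Subtract a small constant, take the positive part on $S_L$, and extend by zero. We obtain $\liminf_nR_n(0,(nS_L)^c)\ge1/E(\varphi_L)$. This gives (6.1). It also confines each ball to some $nS_L$, so Gromov–Hausdorff-vague convergence follows from part 1.

The process associated with $G_n$ is the walk that jumps at rate $\mathfrak mn\rho_n$. So its image converges to $\mathcal X$. The jumps of this image tend to zero uniformly on compact sets, so $\mathcal X$ is continuous. The law of large numbers for the Poisson clock then gives the discrete-time statement.

Finally, $\mathcal X_t$ has a density, so it almost surely avoids the countably many glued points. At all other points $\Pi^{-1}$ is continuous. This gives the finite-dimensional convergence in $\mathbb R$. ∎

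## 7. Dimension two: the effective-medium estimate

From now on $d=2$, and notation from Sections 2–6 is reassigned. Let $Y$ be the continuous-time walk that crosses each edge at rate one. Let $-L$ be its generator, $\mathcal E$ its Dirichlet form, and $\mathcal E_0\le\mathcal E$ the nearest-neighbour part. Since $G$ is recurrent [3], $Y$ does not explode and the form domain is $\{u\in\ell^2:\mathcal E(u)<\infty\}$.

Fix $\lambda>0$ and let $U=U_\lambda=(\lambda+L)^{-1}$. No constant in this section depends on $\lambda$. Orient each pair $e=\{x,y\}$, open or not, and put
$$\delta_e=\mathbf 1_x-\mathbf 1_y,\qquad\nabla_eu=\langle\delta_e,u\rangle,\qquad M(e,e')=\langle\delta_e,U\delta_{e'}\rangle,\qquad S_e=1+M(e,e).$$
Comparison with $\mathbb Z^2$ gives $S_e\le C\log(2+|x-y|)$. Write $D_eF=F(G\cup\{e\})-F(G)$. If $e$ is closed, the rank-one update formula gives
$$D_eU=-\,U\delta_e\otimes U\delta_e/S_e.\tag{7.1}$$

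The following deterministic bound is the key to the argument.

**Lemma 7.1.** *For $q>2$, $\ \sum_{e'}p_{e'}|M(e,e')|^q\le C_qS_e$.*

*Proof.* We first check the Sobolev inequality
$$\sum_{z\ne0}|z|^{-4}\|g(\cdot+z)-g\|_r^r\le C_r\mathcal E_0(g)^{r/2}\qquad(g\in\ell^2,\ r>2).\tag{7.2}$$
Let $g_j$ be the Fourier projection of $g$ onto $2^{-j-1}\pi<|\xi|_\infty\le2^{-j}\pi$, and let $b_j^2=\mathcal E_0(g_j)$. The Hausdorff–Young and Hölder inequalities give
$$\|g_j(\cdot+z)-g_j\|_r\le C2^{2j/r}\min(1,2^{-j}|z|)\,b_j.$$
So the left side of (7.2) is at most $C\sum_i\big(\sum_j2^{2(j-i)/r}\min(1,2^{i-j})b_j\big)^r$. The convolution kernel is summable, so this is at most $C\|b\|_r^r\le C\|b\|_2^r$.

Now let $v=U\delta_e$ and $w>0$. For $i\in\mathbb Z$ put $h_i(t)=\int_0^t\mathbf 1_{[iw,(i+1)w]}$. Testing the equation for $v$ against $h_i(v)$ gives
$$\mathcal E_0(h_i(v))\le\mathcal E(h_i(v),v)+\lambda\langle h_i(v),v\rangle=\nabla_eh_i(v).$$
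The numbers on the right lie in $[0,w]$ and sum to $M(e,e)$. If $|\nabla_{e'}v|\ge2w$, then $|\nabla_{e'}h_i(v)|=w$ for some $i$. So (7.2) gives
$$\sum_{e'}p_{e'}\mathbf 1\{|M(e,e')|\ge2w\}\le C_rS_e\,w^{-r/2-1}.$$
Integrate against $w^{q-1}dw$, using $2<r<2q-2$ for $w<1$ and $r>2q-2$ for $w\ge1$. ∎

Let $\tilde G$ be obtained from $G$ by choosing $t$ uniformly in $[0,1]$ and resampling each pair with probability $t$. For square-integrable $F$ and $H$,
$$|\operatorname{Cov}(F,H)|\le C\sum_ep_e\,\mathbb E\big|D_eF(G)\,D_eH(\tilde G)\big|.\tag{7.3}$$
Indeed, the Walsh expansion gives the standard identity $\operatorname{Cov}(F,H)=\sum_ep_e(1-p_e)\mathbb E[\Delta_eF(G)\Delta_eH(\tilde G)]$, where $\Delta_e$ is the difference between $e$ open and $e$ closed. The product does not depend on the states of $e$. The pair $e$ is closed in both graphs with probability at least $(1-p_e)^2$, which is bounded below over all $e$ with $p_e<1$. This gives (7.3). In particular, $\operatorname{Var}F\le C\sum p_e\mathbb E(D_eF)^2$.

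Define $s_e=\mathbb ES_e$ and the *effective conductances* $c_e=p_e\mathbb ES_e^{-1}$. For $e=\{0,z\}$ we write $s_z$ and $c_z$.

**Lemma 7.2.** *We have $\operatorname{Var}S_e\le Cs_e$, and $\mathbb ES_e^{-q}\le C_qs_e^{-q}$ for $q\ge1$. Consequently*
$$1\le c_es_e/p_e\le1+Cs_e^{-1/2}\qquad\text{whenever }p_e>0.$$

*Proof.* Write $M=M(e,e')$. By (7.1), $|D_{e'}S_e|\le M^2$, so the variance bound follows from Lemma 7.1.

Let $W=K+S_e$, with $K$ a large constant. Adding $e'$ decreases $W$ by a factor at most $1+M^2$. So $|D_{e'}W^{-q}|\le qM^2(1+M^2)^{q+1}W^{-q-1}$. By Lemma 7.1,
$$\operatorname{Var}(W^{-q})\le(C_q/K)\,\mathbb EW^{-2q},\qquad\operatorname{Var}W\le(C/K)(\mathbb EW)^2.$$
For large $K$, the events $\{W^{-q}\ge\frac12\mathbb EW^{-q}\}$ and $\{W\ge\frac12\mathbb EW\}$ both have probability greater than $1/2$. They therefore intersect, so $\mathbb EW^{-q}\le2^{q+1}(\mathbb EW)^{-q}$. This gives the negative moments. The last assertion follows from the Jensen and Cauchy–Schwarz inequalities. ∎

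The operator $\mathbb EU$ is a convolution. Its Fourier multiplier is the continuous, even, nonnegative function
$$g_\lambda(\xi)=\int_0^\infty e^{-\lambda t}\,\mathbb Ee^{i\xi\cdot Y_t}\,dt,$$
where the expectation is over both the graph and the walk. Define $\Psi_\lambda$ by $g_\lambda=1/(\lambda+\Psi_\lambda)$, and put
$$\psi_\lambda(\xi)=\sum_zc_z(1-\cos\xi\cdot z),\qquad\chi_\lambda(\xi)=\sum_zp_zs_z^{-3}(1-\cos\xi\cdot z)\le\psi_\lambda(\xi).$$

**Proposition 7.3.** *We have $\Psi_\lambda\asymp\psi_\lambda$ and $|\Psi_\lambda-\psi_\lambda|\le C\sqrt{\psi_\lambda\chi_\lambda}$.*

*Proof.* Let $\bar L$ be the Laplacian with conductances $c_e$; its multiplier is $\psi_\lambda$. For real $f\in\ell^2$, put $u=Uf$ and $\bar u=(\lambda+\bar L)^{-1}f$. Test the equation for $u$ against $\bar u$, and the equation for $\bar u$ against $\mathbb Eu$. This gives
$$\langle f,\bar u-\mathbb Eu\rangle=\sum_e\nabla_e\bar u\,\Big(\mathbb E[\mathbf 1_{e\in G}\nabla_eu]-c_e\mathbb E\nabla_eu\Big).\tag{7.4}$$
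Put
$$\mathcal A=\mathbb E\mathcal E(u),\qquad\mathcal B=\sum_ep_es_e^{-3}(\nabla_e\bar u)^2.$$
We show that (7.4) is $O(\sqrt{\mathcal A\mathcal B})$.

Let $\theta_e=\nabla_eu/S_e$. By (7.1), the value of $\nabla_eu$ in $G\cup\{e\}$ is $\theta_e$ if $e$ is closed, and it is unchanged if $e$ is open. Hence
$$\sum_ep_e\mathbb E\theta_e^2\le\mathcal A,\qquad\big|\mathbb E[\mathbf 1_{e\in G}\nabla_eu]-p_e\mathbb E\theta_e\big|\le p_e^{3/2}\,\mathbb E[\mathbf 1_{e\in G}(\nabla_eu)^2]^{1/2}.$$
Since $p_e^2\le Cs_e^{-3}$, replacing $\mathbb E[\mathbf 1_{e\in G}\nabla_eu]$ by $p_e\mathbb E\theta_e$ in (7.4) costs $O(\sqrt{\mathcal A\mathcal B})$. What remains is
$$\sum_ep_e\nabla_e\bar u\,\operatorname{Cov}(\nabla_eu,S_e^{-1}).$$
With $M=M(e,e')$, (7.1) gives
$$|D_{e'}\nabla_eu|\le|M\theta_{e'}|,\qquad|D_{e'}S_e^{-1}|\le\frac{M^2(1+M^2)}{S_{e'}S_e^2}.$$
Let tildes denote values in $\tilde G$. By (7.3), the remaining sum is at most a constant times
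$$\mathbb E\sum_{e,e'}p_ep_{e'}\cdot\frac{|\theta_{e'}|\,|\tilde M|^{3/2}}{\tilde S_{e'}}\cdot\frac{|\nabla_e\bar u|\,|M|\,|\tilde M|^{1/2}(1+\tilde M^2)}{\tilde S_e^2}.$$
Apply Cauchy–Schwarz to the two fractions. For the square of the first, sum over $e$ using Lemma 7.1; the result is at most $C\mathcal A$. For the square of the second, use $M^2|\tilde M|^j\le|M|^{j+2}+|\tilde M|^{j+2}$ for $j=1,3,5$, and sum over $e'$. By Lemmas 7.1 and 7.2, the result is at most
$$C\sum_ep_e(\nabla_e\bar u)^2\,\mathbb E\big[(S_e+\tilde S_e)\tilde S_e^{-4}\big]\le C\mathcal B.$$

We have shown that $\langle f,\bar u-\mathbb Eu\rangle^2\le C\mathcal A\mathcal B$. Also $\mathcal A\le\langle f,\mathbb Eu\rangle-\lambda\|\mathbb Eu\|^2$. Let $\hat f$ concentrate at $\pm\xi$. With $\bar g=1/(\lambda+\psi_\lambda)$, we get
$$(g_\lambda-\bar g)^2\le Cg_\lambda(1-\lambda g_\lambda)\chi_\lambda\bar g^2.$$
In particular $g_\lambda>0$, and the inequality says that $(\Psi_\lambda-\psi_\lambda)^2\le C\Psi_\lambda\chi_\lambda$. Both assertions follow because $\chi_\lambda\le\psi_\lambda$. ∎

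## 8. Proof of Theorem B, parts 1 and 2

From now on $s_z,c_z,\psi,\chi$ denote the limits as $\lambda\downarrow0$, and $s_z^\lambda,c_z^\lambda$ denote the values at $\lambda>0$. Thus $s_z=1+\mathbb ER_G(0,z)$, and Lemma 7.2 still holds by bounded convergence. The nearest-neighbour terms give $\psi_\lambda\ge c|\xi|^2$ on $[-\pi,\pi]^2$. Put
$$\bar R(z)=\frac1{2\pi^2}\int_{[-\pi,\pi]^2}\frac{1-\cos\xi\cdot z}{\psi(\xi)}\,d\xi.$$
Plancherel's identity, Proposition 7.3 and dominated convergence give
$$s_z\asymp\bar R(z),\qquad|s_z-1-\bar R(z)|\le C\int\frac{1-\cos\xi\cdot z}{\psi}\sqrt{\frac\chi\psi}\,d\xi.\tag{8.1}$$
Below, $k$ stands for $\log|z|$ or for $\log(1/|\xi|)$, as appropriate, and is large.

**Crude bounds.** From $c_z\le p_z$ we get $\psi\le Ck|\xi|^2$, and so $s_z\ge c\log k$. Lemma 7.2 then gives $\psi\le C|\xi|^2k/\log k$, and so $s_z\ge c(\log k)^2$. In the other direction, $c_z\ge cp_z/k$ gives $\psi/|\xi|^2\to\infty$. Since $s_z\to\infty$, it follows that $\chi/\psi\to0$ as $\xi\to0$. By (8.1), $s_z\sim\bar R(z)$.

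**Isotropy.** Define
$$T(k)=\frac1{2\pi^2}\int_{|\xi|>e^{-k}}\frac{d\xi}{\psi(\xi)}.$$
We claim that $\bar R(z)=T(k)+O(\log k)$. The region $|\xi|\le ke^{-k}$ contributes $O(\log k)$ to both sides. It remains to bound $\int F(\xi)\cos(\xi\cdot z)\,d\xi$, where $F=\psi^{-1}\mathbf 1\{|\xi|>ke^{-k}\}$ on the torus.

A shift by $h=\pi z/|z|^2$ changes the sign of the cosine, so this integral is at most $\|F-F(\cdot+h)\|_1$ in absolute value. The function $\sqrt\psi$ is subadditive, and $\sqrt{\psi(h)}\le C\sqrt ke^{-k}$. So $|F(\xi)-F(\xi+h)|\le C\sqrt ke^{-k}|\xi|^{-3}$ where both terms are nonzero, which integrates to $O(1)$. The set where exactly one term is nonzero has area $O(ke^{-2k})$ and also contributes $O(1)$. This proves the claim. Hence
$$s_z\sim T(\log|z|),\qquad c_z\sim\frac{\beta|z|^{-4}}{T(\log|z|)}.\tag{8.2}$$

**The differential equations.** Define $\sigma(k)=\frac{\pi\beta}2\int_0^kdj/T(j)$. This tends to infinity because $T(k)\le Ck$. By Taylor expansion and (8.2),
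$$\psi(\xi)=\tfrac12\sum_{|z|\le1/|\xi|}c_z(\xi\cdot z)^2+O(|\xi|^2)\sim\sigma(k)|\xi|^2.\tag{8.3}$$
Differentiating $T$ in polar coordinates gives $T'\sim1/(\pi\sigma)$. Therefore
$$(\sigma T)'\to\kappa:=\frac{\pi\beta}2+\frac1\pi,\qquad\sigma T\sim\kappa k,\qquad\frac{\sigma'}\sigma=\frac{\pi\beta}{2\sigma T}\sim\frac\gamma k.\tag{8.4}$$
So $\sigma$ and $T$ are regularly varying, with indices $\gamma$ and $1-\gamma$. Moreover $\rho_n\sim T(\log n)$ and $\sigma_n\sim\sigma(\log n)$. Together with the variance bound in Lemma 7.2, this proves part 1.

Since $0<\gamma<1$, we now also have
$$\chi(\xi)\le C|\xi|^2\Big(1+\int_0^kT(j)^{-3}dj\Big)\le k^{-c}\psi(\xi).\tag{8.5}$$
By (8.1), $s_z=T(k)(1+O(k^{-c}))$, after decreasing $c$. Under the hypothesis of part 2, the relative errors in (8.2)–(8.4) are therefore all $O(k^{-c})$. Hence $\sigma'/\sigma=\gamma/k+O(k^{-1-c})$, and integration proves part 2. ∎

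## 9. Proof of Theorem B, part 3

Put $k=\log n$ and $q_n(\xi)=\frac12\sum_{|z|\le n}c_z(\xi\cdot z)^2$. This is a quadratic form, and $q_n(\xi)\sim\sigma_n|\xi|^2$.

**Lemma 9.1.** *Uniformly for $0<\lambda\le k^3/n^2$ and $1/k\le n|\xi|\le k$,*
$$\Psi_\lambda(\xi)=q_n(\xi)(1+O(k^{-c})).$$

*Proof.* For $0<\lambda'<\lambda$, the operator $K=U_{\lambda'}-U_\lambda$ is nonnegative, and $LK=\lambda U_\lambda-\lambda'U_{\lambda'}$. By stationarity and comparison with $\mathbb Z^2$,
$$\mathbb E\sum_{e\in G,\ e\ni0}\langle\delta_e,K\delta_e\rangle=2\,\mathbb E(LK)(0,0)\le2\lambda\,\mathbb EU_\lambda(0,0)\le C\lambda\log(1/\lambda).$$
Apply the triangle inequality along a nearest-neighbour path from $0$ to $z$, and let $\lambda'\to0$. This gives
$$0\le s_z-s_z^\lambda\le C|z|^2\lambda\log(1/\lambda).$$
For $|z|\le n/k^3$ the right side is $O(k^{-2})$. For these $z$, we get $0\le c_z^\lambda-c_z\le Cp_z/k^2$ and $s_z^\lambda\ge s_z/2$.

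The terms with $|z|>n/k^3$ contribute $O(|\xi|^2\log k)$ to each of $\psi_\lambda$, $\chi_\lambda$ and $q_n$. Hence
$$\psi_\lambda=q_n+O(|\xi|^2\log k),\qquad\chi_\lambda\le8\chi+C|\xi|^2\log k.$$
Since $\sigma_n=k^{\gamma+o(1)}$, the lemma follows from (8.5) and Proposition 7.3. ∎

Let $Z_t=n^{-1}Y_{n^2t/\sigma_n}$, and let $\zeta$ be an independent exponential time with mean $h\ge h_0:=\sigma_n/k^3$. Lemma 9.1, with $\lambda=\sigma_n/(n^2h)$, says that for $1/k\le|\eta|\le k$,
$$\mathbb E(1-\cos\eta\cdot Z_\zeta)=\frac x{1+x},\qquad x=\frac{h\,q_n(\eta)}{\sigma_n}(1+O(k^{-c})).\tag{9.1}$$
We also use the standard fact that the environment seen from $Y$ is stationary, reversible and ergodic under the law of $G$ [10].

**Finite-dimensional distributions.** The function $t\mapsto\mathbb Ee^{i\eta\cdot Z_t}$ is nonnegative and nonincreasing, because the operators $\mathbb Ee^{-tL}$ are. By (9.1), its Laplace transform converges to that of $e^{-t|\eta|^2}$. So it converges pointwise to $e^{-t|\eta|^2}$.

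Write $E^G$ for the quenched expectation. Symmetry of the heat kernel and stationarity give
$$\mathbb E\big|E^Ge^{i\eta\cdot Z_t}\big|^2=\mathbb Ee^{i\eta\cdot Z_{2t}}.$$
Hence $E^Ge^{i\eta\cdot Z_t}\to e^{-t|\eta|^2}$ in $L^2$. By the Markov property and stationarity of the environment, the quenched characteristic function of any finite set of increments converges in $L^1$ to the Brownian one. It now suffices to prove tightness under the annealed law. Fix a time horizon $t_*$.

**Increments over times at least $h_0$.** We have $2(1-\cos x)^2=4(1-\cos x)-(1-\cos2x)$ and $q_n(2\eta)=4q_n(\eta)$. So the leading terms cancel in (9.1), and
$$\mathbb E(1-\cos\eta\cdot Z_\zeta)^2\le C\big(h^2|\eta|^4+k^{-c}h|\eta|^2\big).$$
Let $4/k\le\varepsilon\le1$. Averaging over $\eta=re_i$, with $r\in[1/\varepsilon,2/\varepsilon]$ and $i=1,2$, bounds $\mathbb P(|Z_\zeta|>\varepsilon/2)$. To pass to a fixed time, write $Z_h=Z_V-(Z_V-Z_h)$ with $V$ uniform on $[h,2h]$. The densities of $V$ and $V-h$ are at most $e^2$ times that of $\zeta$. By stationarity of increments,
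$$\mathbb P(|Z_h|>\varepsilon)\le C\big(h^2\varepsilon^{-4}+k^{-c}h\varepsilon^{-2}\big).$$
Choose $J$ with $h_0\le2^{-J}<2h_0$, so that $J=O(\log k)$. The probability that, for some $j\in[j_0,J]$, a dyadic time interval of length $2^{-j}$ in $[0,t_*]$ has increment larger than $j^{-2}$ is at most
$$C\sum_{j\ge j_0}2^{-j}j^8+o(1).$$
By chaining, this controls the modulus of continuity on the grid $2^{-J}\mathbb Z$.

**Shorter times.** It remains to show that the largest oscillation of $Z$ on a grid interval tends to zero in probability. For $Y$, these intervals have length $\tau\asymp n^2/k^3$. Write $Y=Y^1+Y^2+Y^3$, collecting the jumps of length at most $\ell=n/k$, in $(\ell,n]$, and larger than $n$, respectively. The expected number of jumps of $Y^3$ before time $t_*n^2/\sigma_n$ is $O(1/\sigma_n)\to0$.

For $i=1,2$, let $N^i$ be the compensated martingale of $Y^i$. We use the forward–backward decomposition of Lyons and Zheng [23]. On any interval $[0,r]$, time reversal gives
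$$2Y^i_t=N^i_t-(\hat N^i_r-\hat N^i_{r-t}),$$
where $\hat N^i$ has the same annealed law as $N^i$. By Doob's inequality,
$$\mathbb E\sup_{t\le t_*n^2/\sigma_n}|Y_t^2|^2\le Cn^2(\log k)/\sigma_n=o(n^2).$$

For $Y^1$, put $v(x)=\sum|y-x|^2$, where the sum is over neighbours $y$ of $x$ with $|y-x|\le\ell$. The Burkholder–Rosenthal inequality gives
$$\mathbb E\sup_{t\le\tau}|Y^1_t|^4\le C\,\mathbb E\Big(\int_0^\tau v(Y_t)\,dt\Big)^2+C\tau\ell^2.$$
We have $\mathbb Ev(0)\le Ck$ and $\sum_x|\operatorname{Cov}(v(0),v(x))|\le C\ell^2$. Let $-\mathcal L$ be the generator of the environment process, and $-\mathcal L_0$ its nearest-neighbour part, so that $\mathcal L\ge\mathcal L_0$ as forms. With $\bar v=v(0)-\mathbb Ev(0)$, the spectral theorem gives
$$\operatorname{Var}\int_0^\tau v(Y_t)\,dt\le C\tau\langle\bar v,(\tau^{-1}+\mathcal L)^{-1}\bar v\rangle\le C\tau\langle\bar v,(\tau^{-1}+\mathcal L_0)^{-1}\bar v\rangle\le C\tau k\ell^2.$$
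The last step uses that the resolvent kernel of $\mathbb Z^2$ at $1/\tau$ is $O(\log\tau)$. Thus
$$\mathbb E\sup_{t\le\tau}|Y_t^1|^4\le C(\tau^2k^2+\tau k\ell^2)\le C\tau n^2/k.$$
There are $O(n^2/(\sigma_n\tau))$ grid intervals. So $Y^1$ oscillates by more than $\varepsilon n$ on one of them with probability $O(\varepsilon^{-4}/(k\sigma_n))\to0$. This proves tightness.

Finally, by the ergodic theorem, $Y$ makes $(\mathfrak m+o(1))t$ jumps by time $t$, almost surely. Its jump chain is $X$, and the limit process is continuous. The invariance principle for $Y$ therefore gives the one for $X$. ∎
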